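# Short Perturbations for Perfect Matchings, Paths, and Flows in Arbitrary Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be an arbitrary graph with $m$ edges and real edge costs. We describe a lexicographic perturbation scheme that uses polylogarithmically many random bits and, with probability arbitrarily close to one, makes the minimum-cost perfect matching of $G$ unique. The perturbations are positive integers of size $O(m^{1+\delta})$, for any fixed $\delta>0$, and they are chosen without looking at the graph. Thus the Isolation Lemma for perfect matchings survives an exponential reduction in randomness with almost no increase in its weights. The scheme of Svensson and Tarnawski, which also uses polylogarithmic randomness, needs weights of size $m^{O(\log^2 m)}$.

Every linear program for the perfect matching polytope of a complete graph has exponential size. We show that about each of its points, the polytope is nevertheless approximated within a factor of two by a linear program of size $O(m^3)$, and that this local property suffices for isolation. The same scheme gives unique shortest paths, $T$-joins, degree-constrained subgraphs, and minimum-cost flows with polynomially bounded integer capacities. In each case the perturbations have $O(\log m)$ bits, regardless of the genus of the graph.

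## 1 Introduction

Many algorithms for paths, flows, and matchings work only if the optimal solution is unique. Parallel matching algorithms need uniqueness so that all processors converge on the same matching [17]. Algorithms for surface graphs need it so that shortest paths cross in predictable ways [8]. The standard remedy is to give each edge a secondary cost that is consulted only to break ties. A scheme of this kind consumes two resources: the bits in each secondary cost, and the random bits used to choose them.

**Short perturbations.** The Isolation Lemma of Mulmuley, Vazirani, and Vazirani [17] makes the first resource small. Independent uniform weights from $\{1,\dots,2m\}$ single out one member of any family of edge sets with probability at least $1/2$. This takes $\Theta(m\log m)$ random bits. Chari, Rohatgi, and Srinivasan [3] keep the weights polynomial and use $O(\log Z+\log m)$ random bits for families of at most $Z$ sets, but a graph can have exponentially many perfect matchings.

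Erickson, Fox, and Lkhamsuren [8] remove the randomness for paths and flows by using an embedding. Their perturbation of each edge has $O(g+1)$ coordinates on a surface of genus $g$, so it is short only when the genus is small. Some growth is unavoidable for a single perturbation that must work for all costs. A bound of Kane, Lovett, and Rao [14] on the Birkhoff polytope implies that such a perturbation needs $\Omega(k)$ bits per edge for perfect matchings in $K_{k,k}$. In arbitrary graphs, then, one must allow a few random bits, or equivalently a short list of candidate perturbations.

**Few random bits.** Fenner, Gurjar, and Thierauf [10] isolate a perfect matching in any bipartite graph with $O(\log^2 m)$ random bits. Svensson and Tarnawski [19] handle general graphs with $O(\log^3 m)$ random bits. Both schemes shrink the optimal face in many rounds. Each round is scaled down by a polynomial factor, so that it cannot disturb the earlier ones. The resulting weights have size $m^{O(\log m)}$ and $m^{O(\log^2 m)}$, respectively.

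The size of the weights matters, because matching algorithms put them in exponents and so effectively write them in unary. Obtaining polynomially bounded weights is a main question left open by this line of work [10, 19].

### 1.1 Our Results

We obtain polynomially bounded weights for perfect matchings in general graphs. For any constant $\gamma>0$ and any $0<\varepsilon\le 1/2$, our scheme uses
$$O\big(\log^{4+\gamma}(m/\varepsilon)\big)\ \text{random bits}\qquad\text{and weights of size}\qquad O\big((m/\varepsilon)^{1+7/\gamma}\big).$$
It makes the minimum-cost perfect matching unique with probability at least $1-\varepsilon$. For large $\gamma$, the weights approach the $m/\varepsilon$ of the original Isolation Lemma. We know of no earlier scheme for general graphs that combines polynomial weights with polylogarithmic randomness.

Section 3 describes the scheme. It runs a sequence of short pseudorandom walks in the space of weights, with decreasing step lengths, and stops each walk at a random time. Later walks may undo the decisions of earlier ones, so we cannot follow a chain of nested faces. Instead we track how much one more step would lower the optimal value in expectation. A tie forces this quantity to be large. On the other hand, $N$ steps move each coordinate by only about $\sqrt N$, which suggests that a typical step achieves little.

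Turning that suggestion into a proof requires a small linear program, and Rothvoss [18] proved that perfect matchings have none. We show that a weaker property is enough. For each point $p$ of a polytope $P$, we ask only for a small linear program whose feasible region lies between $P$ and the copy of $P$ shrunk halfway toward $p$. In Section 4 we prove that every perfect matching polytope has this property. The proof is short, and it uses no laminar families or uncrossing.

Section 5 applies the scheme to joins, degree-constrained subgraphs, shortest paths, and flows. For paths and flows, it replaces the $O(g+1)$ coordinates of Erickson *et al.* by one $O(\log m)$-bit integer.

Our results fall short of a complete derandomization. Enumerating our seeds gives a list of quasi-polynomial length, which is longer than the lists in [10, 19]. Whether an explicit polynomial-length list of polynomial weights exists remains open. Also, unlike the scheme in [8], ours does not handle arbitrary real capacities.

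### 1.2 Additional Related Work

The method of nested faces extends to matroid intersection [12] and to polytopes with totally unimodular faces [13], again with quasi-polynomial weights. Our theorem does not cover these classes. Hoza recently gave a polynomial-length list of polynomial weights for paths in layered digraphs, proving $\mathsf{NL}=\mathsf{UL}$. Pavan and Vinodchandran extended his method to shallow proof trees [15]. Chatterjee *et al.* [4] placed bipartite matching in $\mathsf{NC}$ by an algebraic argument that avoids isolation.

Several of our ingredients have precedents. Sums of independent pseudorandom steps appear in the generators of Chattopadhyay *et al.* [5]. Lemma 3.2 replaces an optimal solution by an affine function of the costs, in the spirit of affine decision rules in robust optimization [2]. Its estimate on slack functions is the usual level-one inequality from Boolean analysis [16], and Fawzi [9] used related estimates to prove lower bounds on linear programs. The flow constraints in Section 4 follow the linear program of Ventura and Eisenbrand [20] for testing the optimality of one perfect matching. Aprile [1] builds formulations for matroid polytopes from a set of vertices that meets every facet. We need our vertices to meet only the facets near a given point.

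## 2 Preliminaries

**Graphs and perturbations.** Graphs may have parallel edges but no loops. Each undirected edge has two orientations, called *darts*. For a vertex set $S$, let $\partial S$ be the set of edges with exactly one endpoint in $S$. We identify edge sets with their indicator vectors, and write $x(F)=\sum_{e\in F}x(e)$.

The *perfect matching polytope* of $G=(V,E)$ is the convex hull of its perfect matchings. Edmonds [7] proved that it consists of the vectors $x\in\mathbb R^E$ with
$$x\ge 0,\qquad x(\partial\{v\})=1\ \text{ for all } v\in V,\qquad x(\partial S)\ge 1\ \text{ whenever } |S| \text{ is odd}.$$

Given real costs $c$ and a perturbation $w$, the *perturbed cost* of $x$ is the pair $(\langle c,x\rangle,\langle w,x\rangle)$. Pairs are compared lexicographically. We say that $w$ *isolates* a polytope $P$ if $\langle w,\cdot\rangle$ has a unique minimizer over $P$. Thus the perturbed optimum is unique exactly when $w$ isolates the face of $P$ that minimizes $c$.

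**Local size.** All polytopes are bounded and nonempty. A polytope is *integral* if its vertices have integer coordinates. It has *extension complexity* at most $s$ if it is an affine image of a polytope with at most $s$ facets.

We say that $P$ has **local size** at most $s$ if, for every point $p\in P$, there is a polytope $R$ of extension complexity at most $s$ such that
$$\tfrac12(p+P)\ \subseteq\ R\ \subseteq\ P .$$
The polytope $R$ may depend on $p$. It appears only in the analysis and is never computed.

**Lemma 2.1.** *If $P$ has local size at most $s$, then so does every face of $P$ and every affine image of $P$.*

*Proof.* Let $F=P\cap H$ be a face, where $H$ is a supporting hyperplane. Given $p\in F$, take the polytope $R$ for $P$ and $p$. Then $\frac12(p+F)\subseteq R\cap H\subseteq F$. The set $R\cap H$ is a face of $R$, so it is the image of a face of the polytope projecting to $R$. That face has at most $s$ facets.

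For an affine image $\psi(P)$ and a point $\psi(p)$, use $\psi(R)$. ∎

**Balanced random vectors.** All our random vectors take finitely many values. A random vector $X\in\mathbb R^n$ is **$(\rho,\eta)$-balanced** if $\mathbb E X=0$, $\mathbb E XX^{\mathsf T}=I$, and
$$\Pr\big[\,|\langle\theta,X\rangle|>\rho\,\big]\le\eta\qquad\text{for every unit vector }\theta .$$
We build such vectors from the following generator.

**Theorem 2.2 (Gopalan, Kane, and Meka [11]).** *For every $n$ and $0<\zeta<1/2$, there is an explicit generator that maps $O(\log(n/\zeta)(\log\log(n/\zeta))^2)$ uniform bits to a vector $b\in\{\pm1\}^n$ with the following property. For every halfspace, the probability that it contains $b$ is within $\zeta$ of the probability that it contains a uniform vector in $\{\pm1\}^n$.*

## 3 Staged Perturbation

Our scheme is given a dimension $n$, a coordinate bound $B\ge1$, a local size bound $s\ge1$, and an error probability $0<\varepsilon\le1/2$. Fix a constant $\gamma>0$; our asymptotic notation hides factors depending on $\gamma$. Let $A=4nB/\varepsilon$ and $L=\log_2(sA)$.

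The remaining parameters depend on a power of two $\ell\ge2$. Set
$$\eta=2^{-\ell},\qquad \rho=2\sqrt\ell,\qquad \Lambda=4\rho^2=16\ell .$$
Let $q\geq 2$ be the least power of two with $q\ge\Lambda^{\gamma/3}$, and set
$$N=(q\Lambda)^2,\qquad K=q\Lambda^2,\qquad T=\lceil\log_q A\rceil,\qquad M=2NK^{T-1}.$$
There will be $T$ stages, each with fewer than $N$ steps. The step length drops by a factor of $K$ between stages. We will use the identities $K=\Lambda\sqrt N$ and $K/N=1/q$.

We have $N\le4\Lambda^{2+2\gamma/3}$, $K\le q^{1+6/\gamma}$, and $q^{T-1}<A$. Therefore
$$M\le 8\Lambda^{2+2\gamma/3}A^{1+6/\gamma}.\tag{1}$$
We choose $\ell\ge 2$ to be the least power of two for which
$$6s\sqrt\eta\,Bn^{3/2}M\le\varepsilon/8.\tag{2}$$
By (1), we have $\ell=O(L)$.

A **step** is a random vector $u\in\{\pm1\}^n$ with coordinates $u_j=b_jh_j$. Here $b$ comes from Theorem 2.2 with $\zeta=\eta/(4N)$. The vector $h$ is independent of $b$ and consists of pairwise independent uniform signs, which take $O(\log n)$ bits to generate. One step thus uses $O(\ell\log^2\ell)$ random bits.

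The scheme starts from $w_T=(M,\dots,M)$. For $r=T-1$ down to $0$, it chooses $\tau_r$ uniformly from $\{0,\dots,N-1\}$, draws fresh independent steps $u_{r,1},\dots,u_{r,\tau_r}$, and sets
$$w_r=w_{r+1}+K^r\,(u_{r,1}+\dots+u_{r,\tau_r}).$$
The output is $w_0$.

Each coordinate moves by at most $(N-1)\sum_{r<T}K^r<M$ in total. So every $w_r$ has integer coordinates between $1$ and $2M-1$. The number of random bits is
$$O(TN\ell\log^2\ell)=O(L^{3+\gamma}\log A).$$

### 3.1 Analysis

Fix an integral polytope $P\subseteq[0,B]^n$ of local size at most $s$, and let $\operatorname{opt}(w)=\min_{x\in P}\langle w,x\rangle$. For a random vector $X$ with mean zero, define its **saving** at $w$ to be
$$\operatorname{sav}(w,X)=\operatorname{opt}(w)-\mathbb E\operatorname{opt}(w+X).$$
Savings are nonnegative because $\operatorname{opt}$ is concave. They are also homogeneous: $\operatorname{sav}(\lambda w,\lambda X)=\lambda\operatorname{sav}(w,X)$ for $\lambda>0$.

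We will show that the saving of a single step, divided by its length, falls by a factor of $q$ in each stage. We first check that steps and their normalized sums are balanced.

**Lemma 3.1.** *If $u_1,\dots,u_t$ are independent steps and $1\le t\le N$, then $X=(u_1+\dots+u_t)/\sqrt t$ is $(\rho,\eta)$-balanced.*

*Proof.* The factor $h$ gives each step mean zero and identity covariance. By independence, the same holds for $X$.

Fix a unit vector $\theta$, and condition on the factors $h$ of all $t$ steps. Once all but one of the factors $b$ are fixed, the event $\langle\theta,X\rangle>\rho$ is a halfspace in the remaining factor. We can therefore replace the factors $b$ by uniform sign vectors, one at a time, while changing the probability of this event by at most $t\zeta$ in total. For uniform signs, Hoeffding's inequality bounds the probability by $e^{-\rho^2/2}=e^{-2\ell}$. The lower tail is handled in the same way, and $2e^{-2\ell}+2N\zeta\le\eta$. ∎

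The next lemma is the only place where we use local size. Up to a change of scale and a small error, it says that one balanced vector saves as much as any other.

**Lemma 3.2.** *Let $X$ and $Y$ be $(\rho,\eta)$-balanced, with $Y\in\{\pm1\}^n$. Let $\beta=s\sqrt\eta$, and suppose $\beta\le1/2$. For every $w\in\mathbb R^n$,*
$$\operatorname{sav}(w,X)\le\operatorname{sav}(w,\Lambda Y)+2\beta B\sqrt n\,(\|w\|_1+n).$$

*Proof.* Both savings vanish if $P$ is a point, so assume otherwise. For each value of $X$, choose a point $x(X)\in P$ that is optimal for $w+X$. Define
$$p=\mathbb E\,x(X)\in P\qquad\text{and}\qquad C=\mathbb E\big[x(X)X^{\mathsf T}\big].$$
Then
$$\mathbb E\operatorname{opt}(w+X)=\langle w,p\rangle+\operatorname{tr}C.\tag{3}$$
Our plan is to answer the cost vector $w+\Lambda Y$ with a point close to $p+CY/\Lambda$. This choice has the right expected cost, and the work lies in showing that it is usually feasible.

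Take the polytope $R$ for $P$ and $p$. Write $R=\pi(Q)$, where $\pi$ is affine and $Q$ has at most $s$ facets. Within its affine hull, $Q$ is defined by inequalities $\sigma_i(y)\ge0$, one for each facet. Scale each affine function $\sigma_i$ so that its maximum over $Q$ is $1$. By averaging one maximizer of each $\sigma_i$, we obtain a point $y^\circ\in Q$ with $\sigma_i(y^\circ)\ge1/s$ for all $i$.

Because $\frac12(p+P)\subseteq R$, we can choose $y(X)\in Q$ with $\pi(y(X))=\frac12(p+x(X))$. Let $\bar y=\mathbb E\,y(X)$, so that $\pi(\bar y)=p$. For $v\in\mathbb R^n$, define
$$z(v)=(1-\beta)\bar y+\beta y^\circ+\frac2\Lambda\,\mathbb E\big[\langle X,v\rangle\,y(X)\big].$$
Since $\mathbb E\langle X,v\rangle=0$, this is an affine combination of points of $Q$. It therefore lies in the affine hull of $Q$, and we can apply affine maps to it term by term. We get
$$\pi(z(v))=p'+\frac{Cv}{\Lambda}\qquad\text{and}\qquad\sigma_i(z(v))=(1-\beta)\sigma_i(\bar y)+\beta\sigma_i(y^\circ)+\frac2\Lambda\langle a_i,v\rangle,$$
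where $p'=(1-\beta)p+\beta\pi(y^\circ)\in P$ and $a_i=\mathbb E[\sigma_i(y(X))\,X]$.

We next bound the length of $a_i$. Let $\theta$ be a unit vector, and split the expectation according to whether $|\langle\theta,X\rangle|\le\rho$. Using $0\le\sigma_i\le1$ on $Q$ and the Cauchy–Schwarz inequality, we find
$$\langle\theta,a_i\rangle\le\rho\,\sigma_i(\bar y)+\mathbb E\Big[|\langle\theta,X\rangle|\cdot\mathbf 1\big\{|\langle\theta,X\rangle|>\rho\big\}\Big]\le\rho\,\sigma_i(\bar y)+\sqrt\eta .$$
Hence $\|a_i\|_2\le\rho\,\sigma_i(\bar y)+\sqrt\eta$.

Call a value of $Y$ *good* if $|\langle a_i,Y\rangle|\le\rho\|a_i\|_2$ for every $i$. By the union bound, $Y$ is good with probability at least $1-s\eta$. For good $Y$, the choice $\Lambda=4\rho^2$ gives
$$\frac2\Lambda|\langle a_i,Y\rangle|\le\frac{\sigma_i(\bar y)}2+\sqrt\eta\le(1-\beta)\sigma_i(\bar y)+\beta\sigma_i(y^\circ).$$
So $z(Y)\in Q$, and consequently $p'+CY/\Lambda\in R\subseteq P$.

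Let $\Phi(Y)=\langle w+\Lambda Y,\ p'+CY/\Lambda\rangle$. For good $Y$ we have just shown that $\operatorname{opt}(w+\Lambda Y)\le\Phi(Y)$. For any other $Y$ we use the feasible point $p'$. Each coordinate of $CY$ has absolute value at most $B\,\mathbb E_X|\langle X,Y\rangle|\le B\sqrt n$, where $\mathbb E_X$ averages over $X$ with the value of $Y$ held fixed. Thus
$$\operatorname{opt}(w+\Lambda Y)\le\Phi(Y)-\langle w/\Lambda+Y,\,CY\rangle\le\Phi(Y)+B\sqrt n\,(\|w\|_1+n).$$

Finally, $Y$ has mean zero and identity covariance, so
$$\mathbb E\,\Phi(Y)=\langle w,p'\rangle+\operatorname{tr}C\le\langle w,p\rangle+\operatorname{tr}C+\beta B\|w\|_1 .$$
Combining these bounds with (3) and $s\eta\le\beta$ yields
$$\mathbb E\operatorname{opt}(w+\Lambda Y)\le\mathbb E\operatorname{opt}(w+X)+2\beta B\sqrt n\,(\|w\|_1+n),$$
which is the claimed inequality. ∎

Now let $u$ be a fresh step. For $0\le r\le T$, define
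$$\varphi_r=\frac{\mathbb E\operatorname{sav}(w_r,K^ru)}{K^r},$$
where the outer expectation is over $w_r$.

**Lemma 3.3.** *For $0\le r<T$, we have $\varphi_r\le\varphi_{r+1}/q+\varepsilon/8$.*

*Proof.* Condition on $w_{r+1}=w$. Let $S_t$ be the sum of the first $t$ of $N$ independent steps, with $S_0=0$. For $t<N$,
$$\mathbb E\operatorname{sav}(w+K^rS_t,\,K^ru)=\mathbb E\operatorname{opt}(w+K^rS_t)-\mathbb E\operatorname{opt}(w+K^rS_{t+1}).$$
The stopping time $\tau_r$ is uniform, so its average telescopes:
$$\mathbb E\big[\operatorname{sav}(w_r,K^ru)\ \big|\ w_{r+1}=w\big]=\frac1N\operatorname{sav}(w,K^rS_N).\tag{4}$$

Let $\lambda=K^r\sqrt N$. We apply Lemma 3.2 at the point $w/\lambda$, with $X=S_N/\sqrt N$ and $Y=u$. Both vectors are balanced by Lemma 3.1, and (2) implies $\beta\le 1/2$. Since $\|w/\lambda\|_1+n\le3nM$, inequality (2) also bounds the error term by $\varepsilon/8$. Multiplying by $\lambda$, and using $\lambda\Lambda=K^{r+1}$, we obtain
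$$\operatorname{sav}(w,K^rS_N)\le\operatorname{sav}(w,K^{r+1}u)+\lambda\varepsilon/8 .$$
Substitute this into (4), divide by $K^r$, and average over $w$. The result is
$$\varphi_r\le\frac KN\,\varphi_{r+1}+\frac{\varepsilon}{8\sqrt N},$$
and $K/N=1/q$. ∎

It remains to connect savings with ties.

**Lemma 3.4.** *If $w$ does not isolate $P$, then $\operatorname{sav}(w,u)\ge1/2$.*

*Proof.* Let $x$ and $x'$ be distinct optimal vertices. Taking the better of the two after the step gives
$$\operatorname{opt}(w+u)\le\operatorname{opt}(w)+\tfrac12\langle u,x+x'\rangle-\tfrac12|\langle u,x-x'\rangle| .$$
The middle term has mean zero. Choose a coordinate $j$ with $x_j\ne x'_j$. Because $|u_j|=1$ and $P$ is integral,
$$\mathbb E|\langle u,x-x'\rangle|\ge\big|\mathbb E[u_j\langle u,x-x'\rangle]\big|=|x_j-x'_j|\ge1 .\qquad∎$$

A step of length $K^T$ changes the cost of any point of $P$ by at most $K^TnB$, so $\varphi_T\le nB$. Iterating Lemma 3.3, with $q\ge2$ and $q^T\ge A$, gives
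$$\varphi_0\le\frac{nB}{q^T}+\frac\varepsilon4\le\frac\varepsilon2 .$$
By Lemma 3.4 and Markov's inequality, $w_0$ fails to isolate $P$ with probability at most $\varepsilon$.

Lemma 2.1 lets us apply this argument to the face that minimizes any given cost vector. We have proved the following.

**Theorem 3.5.** *Fix $\gamma>0$. Given $n$, $B$, $s$, and $0<\varepsilon\le1/2$, let $L=\log_2(4snB/\varepsilon)$. Our scheme uses $O(L^{3+\gamma}\log(nB/\varepsilon))$ random bits to produce a vector of $n$ positive integers, each of size $O(L^{2+\gamma}(nB/\varepsilon)^{1+6/\gamma})$. For every integral polytope $P\subseteq[0,B]^n$ of local size at most $s$ and every $c\in\mathbb R^n$, the point of $P$ with minimum perturbed cost is unique with probability at least $1-\varepsilon$. This point also minimizes $c$.*

## 4 Perfect Matchings in General Graphs

We now bound the local size of the perfect matching polytope. The difficulty is its exponential family of odd-set constraints.

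Write a given point $p$ as an average of a few perfect matchings. If all of them cross an odd cut at least three times, then the constraint for that cut is far from $p$, and shrinking toward $p$ enforces it automatically. Otherwise, one of them crosses the cut in a single edge. A single flow enforces all the constraints that share this matching and this edge.

**Lemma 4.1.** *Let $G$ be a graph with $m\ge1$ edges that has a perfect matching. Its perfect matching polytope $P$ has local size at most $4m^3$.*

*Proof.* Fix $p\in P$. By Carathéodory's theorem, $p$ is a convex combination of perfect matchings $M_1,\dots,M_k$ with $k\le m+1$. For a vector $x\in\mathbb R^E$ and an index $j$, define edge capacities
$$\mu_j(e)=\begin{cases}1-x(e)&\text{if } e\in M_j,\\ x(e)&\text{otherwise.}\end{cases}$$
Let $P'$ be the set of vectors $x\ge0$ that satisfy $x(\partial\{v\})=1$ at every vertex, together with the following condition.

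> For every $j$ and every edge $e=ab$ of $M_j$, there is a flow of value $\mu_j(e)$ from $a$ to $b$ in $G-e$, in which each dart of each edge $e'$ carries between $0$ and $\mu_j(e')$ units.

These constraints are linear in $x$ and the flow variables, and they bound every variable. There are at most $m(m+1)$ flows, each subject to $4(m-1)$ inequalities. Counting also the $m$ inequalities $x\ge0$, we see that $P'$ has extension complexity at most $4m^3$.

We claim that $P\subseteq P'$. By convexity, it suffices to consider a perfect matching $x$. In that case $\mu_j$ is the indicator vector of the symmetric difference of $x$ and $M_j$, which is a union of disjoint cycles. If $e=ab\in M_j$ lies on one of these cycles, send one unit from $a$ to $b$ around the rest of that cycle. Otherwise $\mu_j(e)=0$, and the zero flow will do.

Next we claim that $\frac12(p+x)\in P$ for every $x\in P'$. This point is nonnegative and satisfies the degree equations. So by Edmonds' theorem we need only check the constraint for each odd set $S$. Every perfect matching has an odd number of edges in $\partial S$, which leaves two cases.

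*Case 1: Every $M_j$ has at least three edges in $\partial S$.* Then $p(\partial S)\ge3$. Since $x\ge0$, the average of $p(\partial S)$ and $x(\partial S)$ is at least $3/2$.

*Case 2: Some $M_j$ has exactly one edge $e=ab$ in $\partial S$.* The set $S$ separates $a$ from $b$. The flow for $j$ and $e$ must therefore carry $1-x(e)$ units across $\partial S\setminus\{e\}$. None of these edges belongs to $M_j$, so their total capacity is $x(\partial S)-x(e)$. It follows that $x(\partial S)\ge1$. We also have $p(\partial S)\ge1$, so the average is at least $1$.

The two claims show that $R=\frac12(p+P')$ satisfies $\frac12(p+P)\subseteq R\subseteq P$. Finally, $R$ is an affine image of $P'$, so its extension complexity is at most $4m^3$. ∎

We apply Theorem 3.5 with $n=m$, $B=1$, and $s=4m^3$. Then $L=O(\log(m/\varepsilon))$, and the factor $L^{2+\gamma}$ in the weights is $O((m/\varepsilon)^{1/\gamma})$. This gives our main result.

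**Theorem 4.2.** *Fix $\gamma>0$. Given only $m$ and $0<\varepsilon\le1/2$, we can use $O(\log^{4+\gamma}(m/\varepsilon))$ random bits to compute $m$ positive integers of size $O((m/\varepsilon)^{1+7/\gamma})$ with the following property. Let $G$ be any graph with $m$ edges that has a perfect matching, and let $c$ be any real costs on its edges. With probability at least $1-\varepsilon$, the perfect matching of minimum perturbed cost is unique. This matching also has minimum cost with respect to $c$.*

Setting $\varepsilon=1/2$ and enumerating the seeds gives a deterministic statement.

**Corollary 4.3.** *For every fixed $\gamma>0$, there is an explicit list of $2^{O(\log^{4+\gamma}m)}$ weight functions, with positive integer values of size $O(m^{1+7/\gamma})$, that has the following property. For every graph with $m$ edges that has a perfect matching, at least half of the functions give a unique minimum-weight perfect matching.*

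## 5 Applications

Local size is preserved by projections, so our scheme applies to problems that reduce to matching through gadgets. The gadgets appear only in the analysis, and they need no perturbations of their own. Throughout this section, $\gamma>0$ is fixed and $0<\varepsilon\le1/2$.

### 5.1 Joins and Degree-Constrained Subgraphs

Let $G=(V,E)$ be a graph with $m$ edges and no isolated vertices. Given $U\subseteq V$, a *$U$-join* is an edge set whose odd-degree vertices are exactly those of $U$. Given integers $0\le f(v)\le\deg v$, an *$f$-factor* is an edge set with degree $f(v)$ at every vertex $v$.

We use the classical reductions of these problems to perfect matching. Replace each edge by two new vertices, one for each end, connected by a *link*. The remaining edges depend on the problem.

- For joins, form a clique on the ends at each vertex $v$. Add one more vertex to this clique if $\deg v$ and $|U\cap\{v\}|$ have different parities.
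- For factors, connect the ends at each vertex $v$ completely to $\deg v-f(v)$ new vertices.

A set of links is the restriction of a perfect matching to the links exactly when it is a $U$-join, or an $f$-factor, respectively. The convex hull of the joins or factors is thus a projection of the perfect matching polytope of a graph with $O(m^2)$ edges. By Lemmas 2.1 and 4.1, it has local size $O(m^6)$, and Theorem 3.5 applies.

**Theorem 5.1.** *With $O(\log^{4+\gamma}(m/\varepsilon))$ random bits, we can compute positive integer perturbations of size $O((m/\varepsilon)^{1+7/\gamma})$ with the following property. For any real costs, any feasible instance of the minimum-cost $U$-join or $f$-factor problem on $m$ edges has a unique perturbed optimum with probability at least $1-\varepsilon$.*

### 5.2 Flows and Shortest Paths

Finally, we return to the problems considered by Erickson *et al.* [8]. Consider a directed graph with $m$ arcs, integer capacities at most $B$, and feasible integer demands. Its feasible flows form an integral polytope in $[0,B]^m$ [6]. This polytope has at most $2m$ facets, so it has local size at most $2m$.

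**Theorem 5.2.** *With $O(\log^{4+\gamma}(mB/\varepsilon))$ random bits, we can compute positive integer perturbations of size $O((mB/\varepsilon)^{1+7/\gamma})$ with the following property. For any such network and any real costs, the flow of minimum perturbed cost is unique with probability at least $1-\varepsilon$.*

Now suppose that $G$ has real edge lengths and no negative cycles. Our perturbations are positive, so every cycle has positive perturbed length.

If $G$ is directed, every integral unit flow from $a$ to $b$ with unit capacities decomposes into a simple path and cycles. The optimal such flows are therefore exactly the shortest paths from $a$ to $b$. If $G$ is undirected, the same reasoning applies to $\{a,b\}$-joins, even when some edges have negative length.

At most $4m^2$ ordered pairs of distinct vertices are connected by paths. We run the scheme with error probability $\varepsilon/(4m^2)$ and take a union bound over these pairs.

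**Corollary 5.3.** *Let $G$ be a directed or undirected graph with $m$ edges, real edge lengths, and no negative cycles. With $O(\log^{4+\gamma}(m/\varepsilon))$ random bits, we can compute positive integer perturbations of $O(\log(m/\varepsilon))$ bits each, without examining $G$, that have the following property. With probability at least $1-\varepsilon$, all shortest simple paths in $G$ are simultaneously unique with respect to the perturbed lengths.*
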